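\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

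\title[Critical points of planar variational integrals]{Regularity of critical points of planar variational integrals without conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Critical points of uniformly convex two-dimensional variational integrals with natural quadratic growth are shown to have H\"older continuous gradients, provided the integrand has an even homogeneous principal part. No minimality, stationarity or conformal invariance is assumed. Without a principal part, a smooth autonomous integrand can have a bounded discontinuous critical point. The proof rests on a weighted gradient estimate derived from comparison estimates below the natural exponent.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove interior regularity for critical points of variational integrals of the form
\begin{equation*}
\mathcal F(u)=\int_\Om F(x,u,\nabla u)\,dx ,\qquad u:\Om\to\RR^N,
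\end{equation*}
where $\Om\subset\RR^2$ is a bounded open set. A critical point is a map $u\in W^{1,2}(\Om,\RR^N)$ that solves, in the sense of distributions, the system
\begin{equation}\label{EL}
-\dv F_\xi(x,u,\nabla u)+F_y(x,u,\nabla u)=0\quad\text{in }\Om .
\end{equation}
The last term of \eqref{EL} is only known to be integrable, and this makes the problem critical.

We write $Y=(x,y)\in\RR^2\times\RR^N$ and $\jp\xi=(1+|\xi|^2)^{1/2}$ for $\xi\in\RR^{N\times2}$. The integrand $F=F(Y,\xi)$ is of class $C^1$. For some $\La\ge1$ it satisfies the ellipticity conditions
\begin{equation}\label{ell}
\begin{gathered}
(F_\xi(Y,\xi)-F_\xi(Y,\xi')):(\xi-\xi')\ge\La^{-1}|\xi-\xi'|^2,\\
|F_\xi(Y,\xi)-F_\xi(Y,\xi')|\le\La|\xi-\xi'|,
\end{gathered}
\end{equation}
and the natural growth conditions
\begin{equation}\label{growth}
\begin{gathered}
|F|+|F_Y|+\jp\xi|F_\xi|\le\La\jp\xi^2,\\
|F_\xi(Y,\xi)-F_\xi(Y',\xi)|\le\La|Y-Y'|\jp\xi .
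\end{gathered}
\end{equation}
One more assumption is needed, on the behavior of $F$ for large gradients.

\begin{definition}\label{principal}
A function $P(Y,\xi)$ is a principal part of $F$ if $P(Y,t\xi)=t^2P(Y,\xi)$ for all $t\in\RR$, if the $C^{1,1}$ norm of $P$ on $\RR^{2+N}\times\{|\xi|\le1\}$ is at most $\La$, and if for some $\tau\in(0,1]$
\begin{equation}\label{asym}
|F-P|+|F_y-P_y|+\jp\xi|F_\xi-P_\xi|\le\La\jp\xi^{2-\tau}.
\end{equation}
\end{definition}

The basic examples are the quadratic integrands
\begin{equation}\label{quad}
F=P=\sum A^{\alpha\beta}_{ij}(x,y)\,\xi^i_\alpha\xi^j_\beta
\end{equation}
with uniformly positive definite coefficients that are bounded in $C^{1,1}$. In general $P$ need not be a quadratic form, and terms of lower order are allowed. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $F$ satisfies \eqref{ell}--\eqref{growth} and has a principal part. There is $\gamma=\gamma(N,\La,\tau)>0$ such that every solution $u\in W^{1,2}(\Om,\RR^N)$ of \eqref{EL} belongs to $C^{1,\gamma}_{\rm loc}(\Om,\RR^N)$.
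\end{theorem}

If $F$ is smooth, then so is $u$, by Schauder theory. Constraints can be included as well.

\begin{corollary}\label{manifold}
Let $F$ be as in Theorem \ref{main}, and let $\mathcal N\subset\RR^N$ be a smooth compact submanifold without boundary, with nearest point projection $\pi$. Suppose that $u\in W^{1,2}(\Om,\mathcal N)$ and that $\frac{d}{dt}\big|_{t=0}\mathcal F(\pi(u+t\vp))=0$ for all $\vp\in C_c^\infty(\Om,\RR^N)$. Then $\nabla u$ is locally H\"older continuous.
\end{corollary}

\begin{remark}
{\rm Corollary \ref{manifold} applies to maps $u:\Om\to S^2$ and the Oseen--Frank energy
\[
\int_\Om k_1(\dv u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2\,dx
\]
with arbitrary $k_1,k_2,k_3>0$. Indeed, adding a null Lagrangian brings this energy to the form \eqref{quad}, see \cite{HKL}. Thus all of its planar weak equilibria are smooth.}
\end{remark}

For minimizers, regularity in the plane is a classical theorem of Morrey \cite{Mor}. For weak solutions of non-variational systems with quadratic growth it fails \cite{Fr1}. It also fails for \eqref{EL} if $F$ depends on $x$ in a rough way, see Frehse \cite{Fr2} and Beck and Frehse \cite{BF}. The general positive results concern conformally invariant integrals. Gr\"uter \cite{Gru} and Schoen \cite{Sch} treated conformal $H$-surfaces and stationary harmonic maps, H\'elein \cite{Hel} treated all weakly harmonic maps, and Rivi\`ere \cite{Riv} proved Hildebrandt's conjecture that critical points of conformally invariant integrals are continuous. For a recent approach to related systems see \cite{DF}.

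In these works the leading operator is diagonal, and Rivi\`ere's proof uses the form $-\Delta u=\omega\cdot\nabla u$ with $\omega$ antisymmetric. No such form is available for \eqref{EL}. To our knowledge, the regularity of critical points without conformal invariance has remained open even for \eqref{quad} with smooth coefficients independent of $x$; for background see \cite{Gia,BF}. Theorem \ref{main} solves this problem and shows that asymptotic invariance under dilations can take the place of conformal invariance. It contains H\'elein's theorem for smooth targets. It does not contain all of \cite{Riv}, where less smoothness is required and a two-form is allowed that may violate \eqref{ell}.

It is natural to ask whether the principal part can be dispensed with when $F$ is smooth. The answer is negative. The following example, inspired by that of \cite{Fr2}, is constructed in the Appendix.

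\begin{theorem}\label{example}
For $N=2$ there is a $C^\infty$ integrand $F(y,\xi)$, independent of $x$ and even in $\xi$, which satisfies \eqref{ell}--\eqref{growth} and
\begin{equation}\label{logdefect}
|F_\xi:\xi-2F|\le C|\xi|^2/\log(2+|\xi|),
\end{equation}
and for which \eqref{EL} has a bounded discontinuous $W^{1,2}$ solution in a disc.
\end{theorem}

Our starting point is an idea of Adimurthi and Phuc \cite{AP}. They compare a solution with solutions of frozen equations \emph{below} the natural exponent, and insert the comparison into a weighted version of the level set argument of Caffarelli and Peral \cite{CP}. We do this with a weight built from the solution itself, a negative power of a fractional maximal function of its energy. The result (Theorem \ref{weighted}) gives high integrability of $\nabla u$ off a set of small capacity. This justifies inner variations up to an error that is superlinear in the energy. Exponents below the natural one have been used before for critical systems, to obtain Morrey decay; see, e.g., \cite{MPS,MS}.

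Two further steps are needed. In Section \ref{local} we improve the obvious comparison error, which is the energy $E$, to $E^\alpha$ with $\alpha>1$. In Section \ref{blow} we show that a singularity would produce point charges in a blow-up, and we select a charge that is nearly maximal relative to its energy. Since $\alpha>1$, the charge must drop at the scale where this energy splits. The Pohozaev identity obtained from the inner variations forbids such a drop. The use of strict subadditivity is borrowed from concentration-compactness \cite{Lio}, and the use of a Pohozaev identity on annuli goes back to \cite{SU}.

\medskip
\noindent{\bf Notation:} We write $X\lesssim X'$ if $X\le CX'$, where $C$ depends only on $N,\La,\tau$ unless we say otherwise. Discs are open, $B_\rho=B_\rho(0)$, $\theta B$ is the concentric dilate of $B$, and $h_B$ is the mean of $h$ over $B$. A prime on an exponent denotes its H\"older conjugate. With $s\in(3/2,2)$ fixed in Lemma \ref{meyers}, and $B$ of radius $\rho$, we put
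\[
[V]_B=\rho\Big(\fint_B|V|^s\Big)^{1/s}.
\]
The norm $\|h\|_{*,B}$ of a distribution is the supremum of $\langle h,\vp\rangle$ over all $\vp\in W_0^{1,s'}(B)$ with $\rho(\fint_B|\nabla\vp|^{s'})^{1/s'}\le1$. Such $\vp$ satisfy
\begin{equation}\label{morreyemb}
|\vp(x)-\vp(x')|\lesssim(|x-x'|/\rho)^\delta,\qquad \delta:=2/s-1 .
\end{equation}
In particular $\|h\|_{*,B}\lesssim\|h\|_{L^1(B)}$. Also $\|\dv V\|_{*,B}\lesssim[V]_B$.

\section{Local comparison estimates}\label{local}

From now on $F$ and $u$ are as in Theorem \ref{main}. We set
\[
Y(x)=(x,u(x)),\quad g=\jp{\nabla u},\quad \sigma=F_\xi(Y,\nabla u),\quad f=-F_y(Y,\nabla u),
\]
so that $-\dv\sigma=f$. By approximation, test functions in $W_0^{1,2}\cap L^\infty$ are allowed. For a disc $B$ let
\[
A(B)=\Big(\fint_Bg^s\Big)^{1/s},\qquad D(B)=[g]_B,\qquad E(B)=\int_Bg^2 .
\]
Note that $D(B)\lesssim E(B)^{1/2}$.

A \emph{window} is a triple $(x_0,r,c)$ with $0<r\le c\le1$. Put $\vt=r/c$. To work in this window means to replace $u$, $Y$, $g$ by $c^{-1}u(x_0+r\,\cdot)$, $Y(x_0+r\,\cdot)$, $\vt g(x_0+r\,\cdot)$. The new $u$ is a critical point for
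\[
\tilde F(x,y,\xi)=\vt^2F(x_0+rx,cy,\xi/\vt),
\]
and we define $\sigma,f,A,D,E$ from $\tilde F$ and the new $u,g$. Then $g=(\vt^2+|\nabla u|^2)^{1/2}$ and
\begin{equation}\label{window}
\begin{gathered}
|\sigma|\lesssim g,\qquad |f|\lesssim cg^2,\qquad|\nabla Y|\lesssim cg,\\
|\sigma-P_\xi(Y,\nabla u)|\lesssim\vt^\tau g^{1-\tau},\qquad
|f+cP_y(Y,\nabla u)|\lesssim c\,\vt^\tau g^{2-\tau}.
\end{gathered}
\end{equation}
In this section only windows with $c=1$ occur. They leave $D$ and $E$ unchanged.

\subsection{Comparison with frozen systems}
Call a map $\mathcal A:\RR^{N\times2}\to\RR^{N\times2}$ \emph{elliptic} if it satisfies the two inequalities in \eqref{ell}. Then $\mathcal A-\La^3I$ is Lipschitz with constant $k\La^3$, where $k=(1-\La^{-4})^{1/2}<1$. Hence for any two maps $w_1,w_2$ we can write
\begin{equation}\label{linearize}
\mathcal A(\nabla w_1)-\mathcal A(\nabla w_2)=\ba(x)\nabla(w_1-w_2),\qquad\|\ba-\La^3I\|\le k\La^3,
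\end{equation}
with $\ba(x)$ a measurable field of linear maps. We use the following classical facts.

\begin{lemma}\label{meyers}
There is $s=s(N,\La)\in(3/2,2)$ with the following properties. Let $B$ be a disc of radius $\rho$ and let $\ba$ be as in \eqref{linearize}.

{\rm(i)} If $w\in W_0^{1,s}(B)$ and $-\dv(\ba\nabla w)=h$, then $[\nabla w]_B\lesssim\|h\|_{*,B}$.

{\rm(ii)} If $w\in W^{1,s}(B)$ solves the same system and $0<\theta\le1/2$, then
\[
[\nabla w]_{\theta B}\lesssim\theta^\delta[\nabla w]_B+\theta^{-1}\|h\|_{*,B}.
\]

{\rm(iii)} If $\mathcal A$ is elliptic and $w\in W^{1,s}(B)$ solves $\dv\mathcal A(\nabla w)=0$, then for every constant matrix $\xi$
\[
\sup_{\frac12B}|\nabla w-\xi|+\rho^\delta|\nabla w|_{C^\delta(\frac12B)}\lesssim\Big(\fint_B|\nabla w-\xi|^s\Big)^{1/s},
\]
where $|\cdot|_{C^\delta}$ is the H\"older seminorm.
\end{lemma}

Indeed, by Meyers' theorem \cite{Mey}, whose perturbation proof applies to systems, $\dv\ba\nabla$ is an isomorphism from $W_0^{1,l}(B)$ onto $W^{-1,l}(B)$ for $s\le l\le s'$. This gives (i). After a cut-off it also shows that $W^{1,s}$ solutions of the homogeneous system are in $W^{1,s'}(\frac12B)$, with an estimate, which gives (ii). Part (iii) follows by applying this and Caccioppoli's inequality to difference quotients; see \cite{Mor,Gia}.

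Define $s_1\in(s,2)$ by $2/s_1=1/s+1/2$. The inequalities of H\"older and Sobolev--Poincar\'e give
\begin{equation}\label{freeze}
\big[\,|Y-Y_B|\,g\,\big]_B\lesssim\rho^2\Big(\fint_Bg^{s_1}\Big)^{2/s_1}\lesssim E(B)^{1/2}D(B).
\end{equation}

\begin{lemma}\label{basic}
Let $B=B_\rho(x)\subset\Om$, and let $h\in u+W_0^{1,2}(B)$ solve $\dv F_\xi(Y_B,\nabla h)=0$. Then
\begin{equation}\label{comp}
[\nabla u-\nabla h]_B\lesssim\|f\|_{*,B}+E(B)^{1/2}D(B)\lesssim E(B).
\end{equation}
For some $\theta=\theta(N,\La)\in(0,1/2)$, the excess $\Psi(B)=\inf_\xi(\fint_B|\nabla u-\xi|^s)^{1/s}$ satisfies
\begin{equation}\label{excess}
\Psi(\theta B)\le\tfrac12\Psi(B)+CE(B)/\rho .
\end{equation}
If $x$ is a Lebesgue point of $\nabla u$, then
\begin{equation}\label{potential}
|\nabla u(x)|\lesssim A(B)+\int_B\frac{g(x')^2}{|x-x'|}\,dx' .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
-\dv\big(F_\xi(Y_B,\nabla u)-F_\xi(Y_B,\nabla h)\big)=f+\dv\big(\sigma-F_\xi(Y_B,\nabla u)\big).
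\]
Thus \eqref{comp} follows from Lemma \ref{meyers}(i), \eqref{growth} and \eqref{freeze}. With Lemma \ref{meyers}(iii) it yields \eqref{excess}. Summing \eqref{excess} over the discs $\theta^jB$, as in \cite{Min}, we get
\[
|\nabla u(x)-(\nabla u)_B|\lesssim\sum_j\Psi(\theta^jB)\lesssim A(B)+\sum_j\frac{E(\theta^jB)}{\theta^j\rho},
\]
and \eqref{potential} follows.
\end{proof}

\subsection{Comparison with fundamental solutions}
Let $\PP$ be the set of $C^1$ functions $\Pi$ on $\RR^{N\times2}$ that are even and $2$-homogeneous, with $\Pi_\xi$ elliptic. It is compact for the distance $\|\Pi-\Pi'\|=\sup_{|\xi|\le1}|\Pi_\xi-\Pi'_\xi|$. By Definition \ref{principal}, $Y\mapsto P(Y,\cdot)$ is a Lipschitz map into $\PP$.

Let $\be$ and $\be^\perp$ be the radial and angular unit vectors. For $\Pi\in\PP$ and $v\in\RR^N$ define
\[
L(v)=\min_{w\in W^{1,2}(S^1,\RR^N)}\int_{S^1}\Pi(v\otimes\be+w'\otimes\be^\perp).
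\]
A similar cell formula gives the self-energy of a dislocation \cite{GLP}. The minimizer $w$ is unique up to a constant. We set
\[
\Xi_{\Pi,v}=v\otimes\be+w'\otimes\be^\perp,\qquad\Gamma_{\Pi,v}(x)=v\log|x|+w(x/|x|),
\]
so that $\nabla\Gamma_{\Pi,v}=\Xi_{\Pi,v}/|x|$. When $\Pi=P(Y,\cdot)$ we write $L(Y,v)$, $\Xi_{Y,v}$ and $\Gamma_{Y,v}$.

\begin{lemma}\label{fund}
{\rm(i)} $\|\Xi_{\Pi,v}-\Xi_{\Pi',v'}\|_\infty\lesssim|v-v'|+\|\Pi-\Pi'\|\,|v'|$.

{\rm(ii)} $L$ is even, $2$-homogeneous and $C^1$, and $L_v$ is Lipschitz and strongly monotone, uniformly in $\Pi$. For $\Xi=\Xi_{\Pi,v}$ and any $N\times N$ matrix $S$,
\begin{equation}\label{null}
\dv\Pi_\xi(\nabla\Gamma_{\Pi,v})=L_v(v)\,\delta_0,\qquad\int_{S^1}\Pi_\xi(\Xi):S\Xi=L_v(v)\cdot Sv .
\end{equation}

{\rm(iii)} $L(Y,v)$ is bounded in $C^{1,1}$ on $\{|v|\le1\}$, and $L_Y=\int_{S^1}P_Y(Y,\Xi_{Y,v})$.
\end{lemma}

\begin{proof}
The Euler--Lagrange equation for $w$ says that $\Pi_\xi(\Xi)\be^\perp$ is a constant vector. Consider two pairs $(\Pi,v)$, $(\Pi',v')$, with constant vectors $c_1,c_2$ and minimizers $w_1,w_2$. Then
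\[
c_1-c_2=\big(\Pi_\xi(v\otimes\be+w_1'\otimes\be^\perp)-\Pi_\xi(v\otimes\be+w_2'\otimes\be^\perp)\big)\be^\perp+O(\kappa),
\]
where $\kappa=|v-v'|+\|\Pi-\Pi'\|\,\|\Xi_{\Pi',v'}\|_\infty$. We multiply by $w_1'-w_2'$, which has mean zero, and integrate. This gives $\|w_1'-w_2'\|_2\lesssim\kappa$. The same identity then gives $|c_1-c_2|\lesssim\kappa$, and finally $\|w_1'-w_2'\|_\infty\lesssim\kappa$. The case $v'=0$ shows that $\|\Xi_{\Pi,v}\|_\infty\lesssim|v|$, and (i) follows.

Since the minimizer depends continuously on the parameters, the minimum may be differentiated with $w$ held fixed. Thus $L_v=\int_{S^1}\Pi_\xi(\Xi)\be$, and $L_Y$ is as stated. By (i) these derivatives are Lipschitz. Both identities in \eqref{null} follow from the formula for $L_v$ and the constancy of $\Pi_\xi(\Xi)\be^\perp$. For the same reason, with $\Xi'=\Xi_{\Pi,v'}$,
\[
(L_v(v)-L_v(v'))\cdot(v-v')=\int_{S^1}(\Pi_\xi(\Xi)-\Pi_\xi(\Xi')):(\Xi-\Xi')\gtrsim|v-v'|^2.\qedhere
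\]
\end{proof}

For the rest of this section we work in a window with $c=1$ in which $u$ is defined on $B_4$. We put
\[
b=\|g\|_{L^2(B_4)},\qquad d=\|g\|_{L^s(B_4)},
\]
and assume that $b\le1$. Since $g\ge r$, we have $r\lesssim d\lesssim b$. The next lemma shows that, around every point, $u$ is close to a fundamental solution with an error that is summable over the scales.

\begin{lemma}\label{dini}
There is $\theta=\theta(N,\La)\in(0,1/2)$ such that the following holds. For $x\in B_{3/2}$ and $j\ge0$ let $\rho_j=\theta^j/2$, $B^j=B_{\rho_j}(x)$ and $Y_j=Y_{B^j}$. Define $v_j$ and $\Gamma_j$ by
\[
-L_v(Y_j,v_j)=\bq_j:=\int_{B^j}f,\qquad\Gamma_j=\Gamma_{Y_j,v_j}(\cdot-x).
\]
Then $\sum_j|v_j|^2\lesssim b^2$ and $\sum_j[\nabla u-\nabla\Gamma_j]_{B^j}\lesssim b$.
\end{lemma}

\begin{proof}
Fix $\theta$ so that the first term on the right in Lemma \ref{meyers}(ii), with its constant, is at most $\frac12[\nabla w]_B$. For $V\in L^2(B_4)$ let
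\[
e_j(V)=\int_{B^j}|V(x')|^2\Big(\frac{|x'-x|}{\rho_j}\Big)^{\delta/2}dx' .
\]
As $s_1/(2-s_1)=2/\delta$, H\"older's inequality and a geometric series give
\begin{equation}\label{ej}
\rho_j^2\Big(\fint_{B^j}|V|^{s_1}\Big)^{2/s_1}\lesssim e_j(V),\qquad\sum_je_j(V)\lesssim\|V\|_2^2 .
\end{equation}
Write $e_j=e_j(g)\le1$. Testing the system with $(1-|\cdot-x|/\rho_j)^+$, we find $|v_j|\lesssim|\bq_j|\lesssim D(B^j)+e_j\lesssim e_j^{1/2}$. This proves the first claim.

Next, $|\bq_j-\bq_{j+1}|\lesssim e_j$ and $|Y_j-Y_{j+1}|\lesssim e_j^{1/2}$. By Lemma \ref{fund},
\[
[\nabla\Gamma_j-\nabla\Gamma_{j+1}]_{B^{j+1}}\lesssim|\bq_j-\bq_{j+1}|+|Y_j-Y_{j+1}|\,|v_j|\lesssim e_j .
\]
In $B^j$ we have
\[
-\dv\big(P_\xi(Y_j,\nabla u)-P_\xi(Y_j,\nabla\Gamma_j)\big)=f-\bq_j\delta_x+\dv\big(\sigma-P_\xi(Y_j,\nabla u)\big).
\]
By \eqref{morreyemb}, $\|f-\bq_j\delta_x\|_{*,B^j}\lesssim e_j$. By \eqref{window}, \eqref{freeze} and \eqref{ej},
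\[
[\sigma-P_\xi(Y_j,\nabla u)]_{B^j}\lesssim e_j+(r\rho_j)^\tau D(B^j)^{1-\tau}\lesssim e_j+\rho_j^\tau b .
\]
Hence, by Lemma \ref{meyers}(ii), the numbers $\ep_j=[\nabla u-\nabla\Gamma_j]_{B^j}$ satisfy
\[
\ep_{j+1}\le\tfrac12\ep_j+C(e_j+\rho_j^\tau b).
\]
Since $\ep_0\lesssim b$, summation completes the proof.
\end{proof}

As a consequence, the sign of a quadratic expression in $\nabla u$ can be tested on fundamental solutions.

\begin{lemma}\label{average}
Let $Q(Y,z,\xi)$, $z\in\RR^N$, be $2$-homogeneous in $\xi$ and $1$-Lipschitz in all variables on $\{|\xi|\le1\}$. Suppose that
\[
\overline Q(Y,z,v):=\int_{S^1}Q(Y,z,\Xi_{Y,v})\ge0\quad\text{for all }Y,z,v.
\]
Let $z\in W^{1,2}(B_4,\RR^N)$ with $\|\nabla z\|_2\lesssim1$, and let $\vp\ge0$ be $1$-Lipschitz and vanish outside $B_1$. Then
\[
\int\vp\,Q(Y,z,\nabla u)\ge-C(b^3+d^2).
\]
\end{lemma}

\begin{proof}
Let $J(x')=d+\int_{B_2}g(x)^2|x-x'|^{-1}dx$. By \eqref{potential}, $\ep_*|\nabla u|\le J$ a.e.\ in $B_1$ for a small constant $\ep_*>0$. For $t\ge0$ define
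\[
W(Y,z,\xi,t)=\frac{Q(Y,z,\xi)}{\max\{t,\ep_*|\xi|\}},
\]
with $W=0$ when $\xi=0$. Then $|W|\lesssim|\xi|$. Moreover $W$ is Lipschitz in $(\xi,t)$ with constant $C$, and Lipschitz in $(Y,z)$ with constant $C|\xi|$. Put $\mathcal W=\vp\,W(Y,z,\nabla u,J)$. Since $\vp Q=\mathcal WJ$, Fubini's theorem gives
\[
\int\vp\,Q(Y,z,\nabla u)=d\int\mathcal W+\int_{B_2}g(x)^2\int\frac{\mathcal W(x')}{|x'-x|}\,dx'\,dx .
\]
The first term is $O(d^2)$. It suffices to bound the inner integral below by $-Cb$ for a.e.\ $x$. The region $|x'-x|\ge1/2$ contributes $O(d)$. So we may assume that $x\in B_{3/2}$ and use the notation of Lemma \ref{dini}.

Let $R_j=B^j\setminus B^{j+1}$, $z_j=z_{B^j}$ and $J_j=E(B^j)/|\cdot-x|$. On $R_j$ we compare $\mathcal W$ with
\[
\mathcal W_j=\vp(x)\,W(Y_j,z_j,\nabla\Gamma_j,J_j).
\]
Since $|v_j|\lesssim E(B^j)$, we have $\ep_*|\nabla\Gamma_j|\le J_j$ if $\ep_*$ was chosen small enough. Therefore
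\[
\int_{R_j}\frac{\mathcal W_j(x')}{|x'-x|}\,dx'=\frac{\vp(x)\log(1/\theta)}{E(B^j)}\,\overline Q(Y_j,z_j,v_j)\ge0 .
\]
On the other hand,
\begin{align*}
\int_{R_j}\frac{|\mathcal W-\mathcal W_j|}{|x'-x|}\,dx'
&\lesssim[\nabla u-\nabla\Gamma_j]_{B^j}+\frac1{\rho_j}\int_{R_j}|J-J_j|\\
&\quad+|v_j|\Big(\rho_j+\fint_{B^j}\big(|Y-Y_j|+|z-z_j|\big)\Big).
\end{align*}
The first terms sum to $O(b)$ by Lemma \ref{dini}. So do the last terms, by the inequalities of Cauchy--Schwarz and Poincar\'e and by \eqref{ej} for $\nabla Y$ and $\nabla z$. For the middle terms, let $x''\in B_2\setminus\{x\}$ and $t_j=|x''-x|/\rho_j$. Then
\[
\frac1{\rho_j}\int_{R_j}\Big|\frac1{|x'-x''|}-\frac{\mathbf 1_{B^j}(x'')}{|x'-x|}\Big|\,dx'\lesssim\min\{t_j^{1/2},t_j^{-1}\},
\]
and the sum over $j$ of the right-hand side is bounded. Integrating against $g(x'')^2dx''$, we see that the middle terms sum to $O(b^2+d)=O(b)$.
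\end{proof}

\subsection{An improved comparison estimate}
We now use the variational structure of \eqref{EL} to improve the trivial bound $\|f\|_{*,B_1}\lesssim b^2$.

\begin{proposition}\label{gain}
Let $\alpha=1+\delta\tau/8$. Then $\|f\|_{*,B_1}\lesssim b^{2\alpha}+b^{1/2}d$.
\end{proposition}

\begin{proof}
If $d\ge b^{3/2}$, the trivial bound suffices. So assume that $d\le b^{3/2}$, whence $r\lesssim b^{3/2}$. Put $\la=b^{-\tau/4}\ge1$.

{\it Step 1: an algebraic inequality.} Choose $\chi,\chi_1\in C_c^\infty(\RR^N\setminus\{0\})$, radial and nonnegative, with $\chi=1$ on the unit sphere and $\chi_1=1$ on $\supp\chi$. Define
\[
n(Y,z)=\frac{z}{\sqrt{L(Y,z)}},\qquad\nu=\chi(z)\,n,\qquad S(z)=\chi_1(z)(|z|^2I-z\otimes z),
\]
\[
Q(Y,z,\xi)=P_\xi(Y,\xi):(\la\nu_zS+\nu_y)\xi+P_y(Y,\xi)\cdot\nu .
\]
By Lemma \ref{fund}(iii), $Q$ is $C\la$-Lipschitz on $\{|\xi|\le1\}$. We claim that
\begin{equation}\label{Qbar}
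\overline Q(Y,z,v)\ge-C|v|^2/\la .
\end{equation}
We omit $Y$ from the notation. The range of $S$ is orthogonal to $\nabla\chi$, and $n_zz=0$. Hence
\[
\nu_zS=\frac{\chi|z|^2}{\sqrt{L(z)}}\Big(I-\tfrac12n\otimes L_v(n)\Big),\qquad\nu_y=-\tfrac12\chi\,n\otimes L_y(n).
\]
By \eqref{null} and Lemma \ref{fund}(iii), $\overline Q=\chi\,\big(\la|z|^2L(z)^{-1/2}\Delta_1+\Delta_2\big)$, where
\begin{align*}
\Delta_1&=2L(v)-\tfrac12(L_v(v)\cdot n)(L_v(n)\cdot v),\\
\Delta_2&=L_y(v)\cdot n-\tfrac12(L_v(v)\cdot n)(L_y(n)\cdot v).
\end{align*}
By homogeneity we may assume that $L(v)=1=L(\pm n)$. Let $\kappa=\min|v\pm n|$. Uniform convexity of $L$ gives $|L_v(v)\cdot n|\le2-\kappa^2/C$ and $|L_v(n)\cdot v|\le2$. Thus $\Delta_1\ge\kappa^2/C$. The function $\Delta_2$ is locally Lipschitz in $v$ and vanishes at $v=\pm n$, so $|\Delta_2|\lesssim\kappa$. Young's inequality now gives \eqref{Qbar}.

{\it Step 2: a test function.} Fix a unit vector $z_0\in\RR^N$. We solve the overdetermined system $\nabla z=\la S(z)\nabla u$ approximately. (Along a curve this is the bicycle equation, see \cite{BLPT}.) Given $z\in L^2(B_4,\RR^N)$, let $z^\sharp$ be the map with mean $z_0$ whose gradient is the orthogonal projection of $\la S(z)\nabla u$ onto the gradients in $L^2(B_4)$. The map $z\mapsto z^\sharp$ is continuous in $L^2$, and its range is bounded in $W^{1,2}$. By Schauder's theorem it has a fixed point $z$. Then $\|\nabla z\|_2\lesssim\la b\le1$ and
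\[
\la S(z)\nabla u-\nabla z=\nabla^\perp\psi,\qquad\psi\in W_0^{1,2}(B_4,\RR^N).
\]
Taking the curl gives $\Delta\psi=\la\big(\partial_1(S(z))\partial_2u-\partial_2(S(z))\partial_1u\big)$. Wente's inequality \cite{Wen,BC} states that the $W_0^{1,2}$ solution of $\Delta\psi=\partial_1h_1\partial_2h_2-\partial_2h_1\partial_1h_2$ in a disc satisfies $\|\nabla\psi\|_2\le C\|\nabla h_1\|_2\|\nabla h_2\|_2$. Hence $\|\nabla\psi\|_2\lesssim\la^2b^2$. The map $\nu=\nu(Y,z)$ belongs to $W^{1,2}\cap L^\infty$, with $\|\nabla\nu\|_2\lesssim\la b$ and
\[
\nabla\nu=(\la\nu_zS+\nu_y)\nabla u+O(r+|\nabla\psi|).
\]

{\it Step 3: conclusion.} Let $\vp$ be as in Lemma \ref{average}. We test the system with $\vp\nu$ and use \eqref{window} together with $r\lesssim b^{3/2}$. This gives
\begin{align*}
\int\nu\cdot\sigma\nabla\vp&=-\int\vp\,(\sigma:\nabla\nu-f\cdot\nu)\\
&=-\int\vp\,Q(Y,z,\nabla u)+O(\la^2b^3+\la b^{2+\tau/2}).
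\end{align*}
By \eqref{Qbar}, Lemma \ref{average} applies to $(C\la)^{-1}(Q+C|\xi|^2/\la)$ for a large $C$. So $-\int\vp Q\lesssim b^2/\la+\la b^3$. Let $\nu_0=\nu(Y_{B_4},z_0)$. Then $\|\nu-\nu_0\|_{s'}\lesssim\la b$, and replacing $\nu$ by $\nu_0$ on the left costs $O(\la bd)$. Altogether,
\[
\nu_0\cdot\int f\vp\lesssim b^2/\la+\la^2b^3+\la b^{2+\tau/2}\lesssim b^{2+\tau/4}.
\]
Here $|\nu_0|$ is comparable to $1$ and the direction of $\nu_0$ is arbitrary. Thus $|\int f\vp|\lesssim b^{2+\tau/4}$.

Finally let $\vp\ge0$ vanish outside $B_1$, with $|\vp|_{C^\delta}\le1$. Put $\ell=b^{\tau/4}$ and $\vp_\ell(x)=\inf_{x'}(\vp(x')+\ell^{\delta-1}|x-x'|)$. Then $\vp_\ell$ is $\ell^{\delta-1}$-Lipschitz and $0\le\vp_\ell\le\vp\le\vp_\ell+\ell^\delta$. Hence
\[
\Big|\int f\vp\Big|\lesssim b^2\ell^\delta+b^{2+\tau/4}\ell^{\delta-1}=2b^{2\alpha}.
\]
In view of \eqref{morreyemb}, this proves the proposition.
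\end{proof}

By Lemma \ref{meyers}(iii) we can fix $C_0=C_0(N,\La)\ge1$ with the following property. Whenever $g\ge r\ge0$ on $B_4$, $\dv\mathcal A(\nabla h)=0$ in $B_1$ with $\mathcal A$ elliptic, and $\|\nabla h\|_{L^s(B_1)}\le2\|g\|_{L^s(B_4)}$, we have
\begin{equation}\label{C0}
r+|\nabla h|\le C_0A(B_4)\quad\text{in }B_{1/2}.
\end{equation}

\begin{definition}\label{regular}
Let $\ep\in(0,1)$. A disc $B$ is regular for a function $g\ge0$ if
\[
\fint_{\frac18B}\big((g-C_0A(B))^+\big)^s\le\ep^sA(B)^s .
\]
Otherwise $B$ is exceptional.
\end{definition}

These notions do not depend on the window.

\begin{corollary}\label{exceptional}
For every $\ep\in(0,1)$ there are $E_0,C_1>0$ such that every exceptional disc $B\subset\Om$ with $E(B)\le E_0$ satisfies $D(B)\le C_1E(B)^\alpha$.
\end{corollary}

\begin{proof}
Use the window with $c=1$ in which $B$ becomes $B_4$, and let $h$ be the comparison map of Lemma \ref{basic} on $B_1$. If $D(B)>C_1E(B)^\alpha$, then \eqref{comp} and Proposition \ref{gain} give
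\[
\|\nabla u-\nabla h\|_{L^s(B_1)}\lesssim(C_1^{-1}+E_0^{1/4})\,d .
\]
For large $C_1$ and small $E_0$ we may apply \eqref{C0}. It gives $(g-C_0A(B_4))^+\le|\nabla u-\nabla h|$ in $B_{1/2}$, and so $B$ is regular.
\end{proof}

\section{Weighted estimates}\label{weights}

Since $\alpha>1$, we can fix $t\in(1,2)$, and then $q$ and $p\in(s,2)$, such that
\[
\beta:=\frac{\alpha(2-t)}t>1,\qquad\frac2q+\frac1t=1,\qquad\frac{2p}{2-p}>q .
\]
Note that $q>4$. The number $\ep\le1/C_0$ in Definition \ref{regular} will be fixed in the proof of Theorem \ref{weighted}, in terms of $N,\La,\tau$.

\begin{definition}
A measure $m\ge0$ controls $g$ in an open set if every exceptional disc $B$ in this set, of radius $\rho$, satisfies $A(B)\le1+m(B)^\alpha/\rho$.
\end{definition}

To \emph{magnify} a disc $B_\rho(a)$ of a window, where $\rho\le1$, is to pass to the window with the same $c$ in which this disc becomes $B_1$. Measures are transported without change of mass. Magnification preserves $D$ and control, and replaces $\vt$ by $\rho\vt$.

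\begin{lemma}\label{morrey}
There is $\gamma_0>0$ such that, if $m$ controls $g$ in $B_R(x)$ and $\rho\le R$, then
\[
D(B_\rho(x))\lesssim(\rho/R)^{\gamma_0}D(B_R(x))+R+m(B_R(x))^\alpha .
\]
\end{lemma}

\begin{proof}
Let $\theta=1/(8C_0)$ and $B=B_\rho(x)$. If $B$ is regular, then $A(\theta B)\le(C_0+C_0^2\ep)A(B)$, so $D(\theta B)\le\frac12D(B)$. If $B$ is exceptional, then $D(\theta B)\le\theta^{-1}D(B)\le\theta^{-1}(R+m(B_R(x))^\alpha)$. Now iterate.
\end{proof}

In the rest of this section we assume that
\begin{equation}\label{setting}
m\text{ controls }g\text{ in }B_3,\qquad A(B_3)\le H,\qquad|m|:=m(B_3)\le H ,
\end{equation}
and implicit constants may also depend on $H$. We extend $g$ and $m$ by zero outside $B_3$ and define
\[
M(x)=\sup_{\rho>0}A(B_\rho(x)),\qquad G(x)=\sup_{\rho>0}\frac{m(B_\rho(x))^\alpha}{\rho},\qquad w=(1+G)^{p-q}.
\]
By Vitali's lemma, for each $\la>0$ there are disjoint discs $B^i$ of radii $\rho_i<m(B^i)^\alpha/\la$ such that
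\begin{equation}\label{vitali}
\{G>\la\}\subset\bigcup_i5B^i,\qquad\sum_i\rho_i^{\,l}\le(|m|^\alpha/\la)^l\quad\text{for all }l\ge1/\alpha .
\end{equation}
In particular,
\begin{equation}\label{weak}
|\{G>\la\}|\le25\pi(|m|^\alpha/\la)^2 .
\end{equation}

\begin{lemma}\label{weight}
For every disc $B$ we have $\sup_{5B}w\le2\cdot70^q\fint_Bw$.
\end{lemma}

\begin{proof}
We may assume that $m\ne0$. Let $B$ have radius $\rho$, and let $x'\in5B$ and $x\in B$. The radii at least $\rho$ contribute at most $7G(x')$ to $G(x)$. The smaller radii only involve the restriction of $m$ to $2B$, and $m(2B)^\alpha\le7\rho\,G(x')$. By \eqref{weak} for this restriction, $G\le70G(x')$ on at least three quarters of $B$.
\end{proof}

The proof of the next theorem follows the scheme of \cite[Section 3]{AP}.

\begin{theorem}\label{weighted}
If $\ep$ is small enough, independently of $H$, then \eqref{setting} implies
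\[
\int_{B_2}M^qw\,dx+\int_{B_2}M^p\,dx\lesssim1 .
\]
\end{theorem}

\begin{proof}
Let $n_0=1600$, $n_1=2C_0n_0$, $\la_j=\la_0n_1^j$ and
\[
\Om_j=\{x\in B_{2+2^{-j-1}}:M(x)>\la_j\}.
\]
A disc with $A\ge\la_j$ has radius at most $3(H/\la_j)^{s/2}$. We choose $\la_0=\la_0(H)\ge2$ so that this is at most $2^{-j}/200$ for all $j\ge0$.

Fix $j$ and write $\la=\la_j$. For $x\in\Om_{j+1}$ with $1+G(x)<\la$, let $B_x$ be the largest disc centered at $x$ with $A(B_x)=n_0\la$. Then $40B_x\subset B_{2+2^{-j-1}}$. Also $M\ge n_0\la/4$ on $B_x$, so $B_x\subset\Om_j$. We have
\[
1+G(x)<\la\le A(40B_x)\le n_0\la ,
\]
and therefore $40B_x$ is regular. Moreover, a disc centered at $x$ with $A>n_1\la$ exists, and any such disc lies in $B_x$.

Select disjoint discs $B^i$ among the $B_x$ so that each $B_x$ lies in some $5B^i$. If $B_x\subset5B^i$, then $x$ belongs to the set $S_i\subset5B^i$ where the Hardy--Littlewood maximal function of $((g-C_0n_0\la)^+)^s\mathbf 1_{5B^i}$ exceeds $(n_0\la)^s$. The weak type $(1,1)$ inequality and the regularity of $40B^i$ give $|S_i|\le C\ep|B^i|$. By Lemma \ref{weight}, $w(S_i)\le C_2\ep\,w(B^i)$ with $C_2=C_2(q)$, where $w(S)=\int_Sw$. We sum over $i$, and use \eqref{weak} on the set $\{1+G\ge\la\}$. This yields
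\[
w(\Om_{j+1})\le C_2\ep\,w(\Om_j)+C\la_j^{p-q-2}.
\]
Now fix $\ep\le1/C_0$ with $C_2\ep n_1^q\le1/2$. Then
\[
\la_{j+1}^qw(\Om_{j+1})\le\tfrac12\la_j^qw(\Om_j)+C\la_j^{p-2}.
\]
As $p<2$, we obtain $\sum_j\la_j^qw(\Om_j)\lesssim1$, which bounds the first integral. The second is bounded by \eqref{weak}, because $M^p\le M^qw+(1+G)^p$.
\end{proof}

We apply this to our solution, in an arbitrary window where \eqref{setting} holds. For $\la\ge1$ take the discs in \eqref{vitali} and define
\[
\zeta_\la=\inf_i\min\{1,\dist(\cdot,5B^i)/\rho_i\},
\]
with $\zeta_\la=1$ if there are none. Since $\alpha(2-t)=\beta t>1$, passing to the limit from finite families shows that $\zeta_\la\in W^{1,t}_{\rm loc}$ and
\begin{equation}\label{cutoff}
\zeta_\la=0\text{ on }\{G>\la\},\quad|\{\zeta_\la<1\}|\lesssim\la^{-2}|m|^{2\alpha},\quad\|\nabla\zeta_\la\|_t\lesssim|m|^\beta .
\end{equation}
By Theorem \ref{weighted},
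\begin{equation}\label{Lq}
\|M\|_{L^q(B_2\cap\{G\le\la\})}\lesssim\la .
\end{equation}

\begin{lemma}\label{testing}
Let $a\in W^{1,t}(B_2)\cap L^\infty$ vanish on $\{G>\la\}$ for some $\la$. Then for all $v\in W_0^{1,2}(B_2,\RR^N)$,
\[
\int a\,\sigma:\nabla v+\int v\cdot\sigma\nabla a=\int a\,f\cdot v .
\]
\end{lemma}

\begin{proof}
For $v\in C_c^\infty$, test the mollified system with $av$. The mollifications of $\sigma$ are bounded by $CM$, and $\nabla a=0$ a.e.\ on $\{G>\la\}$. Thus \eqref{Lq} and dominated convergence give the identity. Since $\sigma\nabla a$ and $af$ belong to $L^{q'}$ and $W_0^{1,2}\subset L^q$, it extends to all $v$.
\end{proof}

The stress-energy tensor of the principal part is the $2\times2$ matrix
\[
T=(\nabla u)^\top P_\xi(Y,\nabla u)-P(Y,\nabla u)\,I .
\]
It has trace zero by Euler's identity. The point of the next result is that $\beta>1$.

\begin{proposition}\label{noether}
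Under \eqref{setting}, for every $\vp\in C_c^\infty(B_1,\RR^N)$,
\begin{equation}\label{flux}
\Big|\int\sigma:\nabla\vp\Big|\lesssim(|m|^\beta+c)\|\nabla\vp\|_\infty .
\end{equation}
Moreover, there is a set $Z\subset B_1$ with $|Z|^{1/t}\lesssim|m|^\beta$ and $\|g\|_{L^q(B_1\setminus Z)}\lesssim1$ such that, for every $X\in C_c^\infty(B_1,\RR^2)$,
\begin{equation}\label{inner}
\Big|\int_{B_1\setminus Z}T:\nabla X\Big|\lesssim(|m|^\beta+\vt^\tau)\|\nabla X\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta=\zeta_1$ and $Z=B_1\cap\{\zeta<1\}$. The bounds on $Z$ and $g$ follow from \eqref{cutoff} and \eqref{Lq}, since $2\alpha/t>\beta$. By Lemma \ref{testing},
\[
\int\sigma:\nabla\vp=\int\zeta f\cdot\vp-\int\vp\cdot\sigma\nabla\zeta+\int(1-\zeta)\,\sigma:\nabla\vp .
\]
The first two terms are $O((c+|m|^\beta)\|\vp\|_\infty)$. For the third, Theorem \ref{weighted}, \eqref{weak} and $t<2$ give
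\[
\int_Zg\lesssim\Big\|\frac M{1+G}\Big\|_{L^q(B_1)}\Big(\int_Z(1+G)^t\Big)^{1/t}\lesssim|m|^{2\alpha/t}\lesssim|m|^\beta .
\]
This proves \eqref{flux}.

For \eqref{inner} assume that $\|\nabla X\|_\infty=1$. For small $h>0$ put
\[
\Phi=\mathrm{id}+hX,\qquad u_h=u\circ\Phi,\qquad v=u_h-u,\qquad a=\zeta\cdot(\zeta\circ\Phi).
\]
We estimate in two ways the quantity
\[
\mathcal E(h)=\int_{B_1}a\,\big(\tilde F(x,u_h,\nabla u_h)-\tilde F(x,u,\nabla u)\big).
\]
Recall that $|u(x)-u(x')|\lesssim|x-x'|(M(x)+M(x'))$ for nearby Lebesgue points $x,x'\in B_1$, see \cite{Haj}. Where $a>0$, both $x$ and $\Phi(x)$ lie in $\{G\le1\}$. Hence $g$, $\nabla u_h$ and $v/h$ are bounded by $C$ in $L^q(B_1\cap\{a>0\})$. Convexity in $\xi$ and Lemma \ref{testing} give
\[
\mathcal E(h)\ge-\int v\cdot\sigma\nabla a+\int a\,v\cdot\int_0^1\big(\tilde F_y(x,u+\theta v,\nabla u_h)-\tilde F_y(x,u,\nabla u)\big)\,d\theta .
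\]
The first term is $O(h|m|^\beta)$, because $2/q+1/t=1$. The inner integral in the second term tends to zero in measure as $h\to0$. It is bounded in $L^{q/2}(B_1\cap\{a>0\})$, and $q/2>q'$. Thus
\[
\mathcal E(h)\ge-Ch|m|^\beta-o(h).
\]

On the other hand, change variables in the term containing $u_h$. Write $\tilde F=\tilde F(x,u,\nabla u)$ and $\tilde T=(\nabla u)^\top\sigma-\tilde FI$. Since $|\tilde F_x|\lesssim rg^2$, we get
\[
\mathcal E(h)=\int\zeta\,(\zeta\circ\Phi^{-1}-\zeta\circ\Phi)\,\tilde F+h\int\zeta^2\,\tilde T:\nabla X+O(hr)+o(h).
\]
Here $\|\zeta\circ\Phi^{-1}-\zeta\circ\Phi\|_t\lesssim h\|\nabla\zeta\|_t$ and $\|\zeta\tilde F\|_{L^{q/2}(B_1)}\lesssim1$. So the first integral is $O(h|m|^\beta)$. We divide by $h$, let $h\to0$, and repeat the argument with $-X$. This gives
\[
\Big|\int\zeta^2\,\tilde T:\nabla X\Big|\lesssim|m|^\beta+r .
\]
Finally $\int_Z\zeta^2|\tilde T|\lesssim|Z|^{1/t}$, $|\tilde T-T|\lesssim\vt^\tau g^{2-\tau}$ and $r\le\vt^\tau$. Hence \eqref{inner} follows.
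\end{proof}

\section{Blow-up estimates}\label{blow}

Let $V$ be a disc or $\RR^2$. A \emph{blow-up} on $V$ is a sequence of windows with $c_k\to0$ and $\vt_k\to0$, together with absolutely continuous measures $m_k$, that has the following property. For each disc $B\Subset V$ and all large $k$, the map $u_k$ is defined on $B$, the measure $m_k$ controls $g_k$ in $B$, and $D_k(B)+m_k(B)$ is bounded independently of $k$. Here the index $k$ refers to the $k$-th window.

\begin{lemma}\label{compact}
Every blow-up has a subsequence for which there are $\Pi\in\PP$, $U\in W^{1,s}_{\rm loc}(V,\RR^N)$ and a Radon measure $m$ such that
\[
\|P(Y_k,\cdot)-\Pi\|\to0\text{ in }L^1_{\rm loc},\qquad\nabla u_k\to\nabla U\text{ in }L^s_{\rm loc},\qquad m_k\overset*\rightharpoonup m .
\]
The distribution $\mu=-\dv\Pi_\xi(\nabla U)$ is a purely atomic measure, and
\begin{equation}\label{atoms}
|\mu(\{x\})|\le C(N,\La,\tau)\,m(\{x\})^\alpha\quad\text{for all }x\in V.
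\end{equation}
\end{lemma}

We call $(\Pi,U,\mu,m)$ a \emph{limit}.

\begin{proof}
We have $\nabla Y_k\to0$ in $L^s_{\rm loc}$, so $\Pi$ and $m$ exist by compactness. The other assertions are local. After a magnification we may assume \eqref{setting} with a fixed $H$. By Theorem \ref{weighted}, $g_k$ is bounded in $L^p(B_2)$. After subtracting constants, a subsequence of $u_k$ converges in $L^q(B_2)$ to some $U$. Also $\sigma_k-\Pi_\xi(\nabla u_k)\to0$ in measure, by \eqref{window}.

Fix $\la\ge1$ and $0\le\chi\in C_c^\infty(B_2)$. Let $a$ be the product of the cut-offs $\zeta_\la$ belonging to $m_k$ and $m_l$. Apply Lemma \ref{testing} to both systems with $v=\chi(u_k-u_l)$. By \eqref{cutoff} and \eqref{Lq},
\[
\int a\chi\,(\sigma_k-\sigma_l):\nabla(u_k-u_l)\le C(\la,\chi,H)\|u_k-u_l\|_{L^q(B_2)}.
\]
On $\{a>0\}$ both gradients are bounded in $L^q$. So we may replace $\sigma_k,\sigma_l$ by $\Pi_\xi(\nabla u_k),\Pi_\xi(\nabla u_l)$ at a cost $o(1)$. Hence $\int a\chi|\nabla u_k-\nabla u_l|^2\to0$ as $k,l\to\infty$. Since $|\{a<1\}|\lesssim\la^{-2}$ and $\la$ is arbitrary, the gradients converge locally in measure. As $p>s$, they converge in $L^s_{\rm loc}$, and $\sigma_k\to\Pi_\xi(\nabla U)$ in $L^1_{\rm loc}$.

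Let $\vp\in C_c^\infty(B_1,\RR^N)$. Split it by a partition of unity subordinate to discs $B^i$ of small radius $\rho$ that meet $\supp\vp$ and whose closed triples have bounded overlap. By Lemma \ref{morrey}, \eqref{setting} holds with a uniform constant after magnifying any $B^i$. We apply \eqref{flux} and let $k\to\infty$. With constants depending on $H$,
\[
|\langle\mu,\vp\rangle|\lesssim(\|\vp\|_\infty+\rho\|\nabla\vp\|_\infty)\sum_im(\overline{3B^i})^\beta ,
\]
\[
\sum_im(\overline{3B^i})^\beta\lesssim\int_{\{\dist(x,\supp\vp)\le4\rho\}}m(\overline{B_{6\rho}(x)})^{\beta-1}dm(x).
\]
Letting $\rho\to0$, we find $|\langle\mu,\vp\rangle|\lesssim\|\vp\|_\infty\sum_{x\in\supp\vp}m(\{x\})^\beta$. Thus $\mu$ is a measure carried by the atoms of $m$. Finally, Lemma \ref{morrey} gives, with constants independent of $H$,
\[
|\mu(\{x\})|\lesssim\limsup_{\rho\to0}[\nabla U]_{B_\rho(x)}\lesssim R+m(\overline{B_R(x)})^\alpha
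\]
for all small $R$. This proves \eqref{atoms}.
\end{proof}

We measure charges in the dual norm
\[
|\bq|_\Pi=\sup\{\bq\cdot v:L(v)\le1\},
\]
where $L$ belongs to $\Pi$. These norms are uniformly equivalent to the Euclidean norm, and $|L_v(v)|_\Pi^2=4L(v)$ by convexity and homogeneity. Fix a radial $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$.

\begin{lemma}\label{liouville}
Let $U\in W^{1,s}_{\rm loc}(\RR^2,\RR^N)$ satisfy $-\dv\Pi_\xi(\nabla U)=\bq\,\delta_0$ and $\sup_R[\nabla U]_{B_R}<\infty$. Then $T_U=(\nabla U)^\top\Pi_\xi(\nabla U)-\Pi(\nabla U)I$ satisfies
\[
\int T_U:(x\otimes\nabla\phi)=-\tfrac14|\bq|_\Pi^2 .
\]
\end{lemma}

\begin{proof}
Choose $v$ with $L_v(v)=-\bq$. By \eqref{null} and \eqref{linearize}, $U-\Gamma_{\Pi,v}$ solves a homogeneous linear system in $\RR^2$. Lemma \ref{meyers}(ii) on $B_R$, with $R\to\infty$, shows that $\nabla U=\Xi_{\Pi,v}/|x|$. In polar coordinates the integral equals
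\[
-\int_{S^1}\big(v\cdot\Pi_\xi(\Xi_{\Pi,v})\be-\Pi(\Xi_{\Pi,v})\big)=-v\cdot L_v(v)+L(v)=-L(v).\qedhere
\]
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{nocharge}
Every limit has $\mu=0$.
\end{theorem}

\begin{proof}
Let $K$ be the least constant such that $|\mu(\{x\})|_\Pi\le Km(\{x\})^\alpha$ for all limits and all $x$. It is finite by \eqref{atoms}. Suppose that $K>0$ and fix $\eta\in(0,1/2)$. Constants below do not depend on $\eta$, and we pass to subsequences freely.

{\it Step 1: the outer scale.} Choose a limit with an atom, say at $0$, such that $\bq=\mu(\{0\})$ satisfies $|\bq|_\Pi>(1-\eta^2)Km(\{0\})^\alpha$. Multiply $c_k$ by $m(\{0\})^\alpha$ and divide $m_k$ by $m(\{0\})$. This changes only the constant $1$ in the definition of control, and a fixed magnification restores it. So we may assume that
\begin{equation}\label{outer}
m(\{0\})=1,\qquad|\bq|_\Pi>(1-\eta^2)K .
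\end{equation}
By Lemma \ref{morrey}, there are $H_0=H_0(N,\La,\tau)$ and a fixed neighborhood of $0$ in which, for large $k$, the measure $m_k$ controls $g_k$ and
\begin{equation}\label{uniform}
D_k(B)\le H_0,\quad m_k(B)\le2\qquad\text{for all discs }B.
\end{equation}
Hence magnifying any sequence of discs that shrink to $0$ gives a blow-up on $\RR^2$ with the same bounds.

For each small fixed $R$, as $k\to\infty$,
\[
\int\sigma_k\nabla(\phi(\cdot/R))\to\int\phi(\cdot/R)\,d\mu,\qquad\int\phi(\cdot/R)\,dm_k\to\int\phi(\cdot/R)\,dm,
\]
and $\fint_{B_R}\|P(Y_k,\cdot)-\Pi\|\to0$. As $R\to0$, the first two limits tend to $\bq$ and $1$. Choose $R_k\to0$ so slowly that these three quantities tend to $\bq$, $1$ and $0$ along each of $R=R_k^2,R_k,R_k^{1/2}$. We magnify $B_{R_k}$ and rename the sequence. Its limit has the same $\Pi$, and $m=\delta_0$. By Lemma \ref{compact} it also has $\mu=\bq\,\delta_0$.

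{\it Step 2: the inner scale.} Since $m_k$ is absolutely continuous, there are $\ell_k>0$ and $a_k\in\overline{B_1}$ with
\[
m_k(B_{\ell_k}(a_k))=\max_{|a|\le1}m_k(B_{\ell_k}(a))=1-\eta .
\]
As $m_k\overset*\rightharpoonup\delta_0$, we have $\ell_k\to0$ and $a_k\to0$. We translate $a_k$ to the origin, which does not affect the limit. Then
\begin{equation}\label{neckmass}
m_k(B_3\setminus B_{\ell_k})\to\eta .
\end{equation}
Magnifying $B_{\ell_k}$ gives a limit $(\Pi',U',\mu',m')$ on $\RR^2$, where $\Pi'$ may differ from $\Pi$. We have $m'(\RR^2)\le1$, and every atom of $m'$ has mass at most $1-\eta$. Thus $\mu'$ is finite, and $\bq'=\mu'(\RR^2)$ satisfies
\begin{equation}\label{innercharge}
|\bq'|_{\Pi'}\le K\sum_xm'(\{x\})^\alpha\le K(1-\eta)^{\alpha-1}.
\end{equation}
Repeat the diagonal argument of Step 1 for this sequence, now with $R\to\infty$. We obtain radii $\rho_k\to0$ with $\rho_k/\ell_k\to\infty$ such that magnifying $B_{\rho_k}$ gives a limit of the form $(\Pi',U'',\bq'\delta_0,m'(\RR^2)\delta_0)$.

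{\it Step 3: the annulus between the two scales.} Cover $\RR^2\setminus\{0\}$ by discs $B^j=B_{|x_j|/10}(x_j)$ whose triples have bounded overlap, with a subordinate partition of unity satisfying $|\nabla\chi_j|\lesssim1/|x_j|$. Below, $j$ runs over the discs that meet $\{\rho_k\le|x|\le2\}$. For large $k$ their triples lie in $B_3\setminus B_{\ell_k}$. Put
\[
X=\big(\phi(x)-\phi(x/\rho_k)\big)\,x ,
\]
so that $\|\nabla(\chi_jX)\|_\infty\lesssim1$. By \eqref{uniform}, Proposition \ref{noether} applies with uniform constants after magnifying $B^j$. It provides sets $Z_j\subset B^j$, and we let $Z=\bigcup_jZ_j$. By H\"older's inequality,
\[
\int_{(B^j\cap Z)\setminus Z_j}|T_k|\lesssim\Big(\frac{|B^j\cap Z|}{|B^j|}\Big)^{1/t}\lesssim\sum_{i:\,B^i\cap B^j\ne\emptyset}m_k(3B^i)^\beta .
\]
Summing \eqref{inner} for the fields $\chi_jX$, and using \eqref{neckmass}, we therefore get
\begin{equation}\label{poho}
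\Big|\int_{\RR^2\setminus Z}T_k:\nabla X\Big|\lesssim\sum_j\big(m_k(3B^j)^\beta+(\vt_k|x_j|)^\tau\big)\lesssim\eta^\beta+o(1).
\end{equation}
Since $T_k$ has trace zero, the integral on the left equals
\[
\int_{\RR^2\setminus Z}T_k:(x\otimes\nabla\phi)-\int_{\RR^2\setminus Z}T_k:\big(x\otimes\nabla(\phi(\cdot/\rho_k))\big).
\]
The first integrand is supported in $\overline{B_2}\setminus B_1$. There $T_k\to T_U$ in measure, and $T_k$ is bounded in $L^{q/2}$ off $Z$. Also $|Z\cap(B_2\setminus B_1)|\to0$, because $m_k\to0$ locally away from the origin. By Lemma \ref{liouville}, the first integral tends to $-\frac14|\bq|_\Pi^2$. After magnifying $B_{\rho_k}$, the same reasoning shows that the second tends to $-\frac14|\bq'|_{\Pi'}^2$.

Now \eqref{outer}, \eqref{innercharge} and \eqref{poho} give
\[
K^2\big((1-\eta^2)^2-(1-\eta)^{2\alpha-2}\big)\le C\eta^\beta .
\]
Divide by $\eta$ and let $\eta\to0$. As $\beta>1$, we arrive at $2(\alpha-1)K^2\le0$, a contradiction.
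\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $x_0\in\Om$. In the original variables, let $\mathcal B_k$ be the family of exceptional discs $B\subset B_{1/k}(x_0)$ with $A(B)\ge k$. We claim that $\mathcal B_k$ is empty for some large $k$.

Suppose not. By Corollary \ref{exceptional}, for large $k$ the number
\[
\kappa_k=\sup_{B\in\mathcal B_k}D(B)/E(B)^\alpha
\]
is positive and finite. Choose $B^k\in\mathcal B_k$ for which the quotient is at least $\kappa_k/2$. Consider the window with $c_k=D(B^k)$ in which $B^k$ becomes $B_1$. Then $c_k\lesssim E(B^k)^{1/2}\to0$, $\vt_k=1/A(B^k)\le1/k$ and $A_k(B_1)=1$. Let $m_k$ be the measure $(\kappa_k/c_k)^{1/\alpha}g^2dx$, transported to this window. Then $m_k(B_1)^\alpha\le2$. An exceptional disc $B\subset B_1$ with $A_k(B)>1$ comes from $\mathcal B_k$, and so $D_k(B)\le m_k(B)^\alpha$. Thus $m_k$ controls $g_k$, and we have a blow-up on $B_1$.

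By Theorem \ref{nocharge}, its limit solves $\dv\Pi_\xi(\nabla U)=0$, and $\fint_{B_1}|\nabla U|^s\le1$. By \eqref{C0}, $|\nabla U|\le C_0$ in $B_{1/8}$. Since $g_k\to|\nabla U|$ in $L^s(B_{1/8})$, the disc $B_1$ is regular for $g_k$ when $k$ is large. This contradiction proves the claim.

Take $k$ with $\mathcal B_k$ empty. In the window $(x_0,1/(3k),1)$ the zero measure controls $g$ in $B_3$. By Theorem \ref{weighted}, $\nabla u\in L^q$ near $x_0$. Hence $E(B)/\rho\le C(u)\rho^{1-4/q}$ for discs $B$ of small radius $\rho$ near $x_0$. Since $q>4$, iteration of \eqref{excess} gives $\Psi(B)\le C(u)\rho^\gamma$ for some $\gamma=\gamma(N,\La,\tau)>0$. Campanato's criterion completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{manifold}]
We use a variant of the standard device of making the target totally geodesic, cf.\ \cite{Hel}. Let $0\le\chi\le1$ be smooth, supported in a tubular neighborhood of $\mathcal N$, and equal to $1$ near $\mathcal N$. Define
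\[
\hat F(x,y,\xi)=\chi(y)\Big(F\big(x,\pi(y),d\pi(y)\xi\big)+|\xi-d\pi(y)\xi|^2\Big)+(1-\chi(y))|\xi|^2 .
\]
This integrand satisfies \eqref{ell}--\eqref{growth} with a larger $\La$. The same formula with $P$ in place of $F$ gives a principal part. Since $d\pi(u)\nabla u=\nabla u$,
\[
\int_\Om\hat F(x,u+t\vp,\nabla u+t\nabla\vp)\,dx=\mathcal F(\pi(u+t\vp))+O(t^2).
\]
So $u$ is an unconstrained critical point for $\hat F$, and Theorem \ref{main} applies.
\end{proof}

\appendix
\section{Proof of Theorem \ref{example}}

\begin{proof}
We first construct a scalar example. Let $\kappa$ be a large constant. For $\ell\ge\kappa$ define
\[
w=\frac\kappa\ell,\qquad V=w+w',\qquad\psi=\kappa\log\ell+\frac\kappa{\ell^2}.
\]
Then $V>0$ and $\psi'=V-V'>0$. Put
\[
a=\frac{2w'}{V\psi'}=-\frac{2\ell^3}{\kappa(\ell-1)(\ell^2-2)} .
\]
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $y\in\RR$ and $\xi\in\RR^2$, with $\ell=\log|\xi|$, set
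\[
F_1(y,\xi)=\tfrac12|\xi|^2\Big(1+\chi(\ell-\kappa)\,a(\ell)\sin\big(y-\psi(\ell)\big)\Big).
\]
On $[\kappa,\infty)$, each derivative of $\psi$ of positive order is bounded independently of $\kappa$. The function $a$ and its derivatives are $O(1/\kappa)$. Therefore
\[
\big|\partial_y^i\partial_\xi^j\big(F_1-\tfrac12|\xi|^2\big)\big|\le C_{ij}\,\kappa^{-1}\jp\xi^{2-j}.
\]
So $F_1$ is smooth and satisfies \eqref{ell}--\eqref{growth} for large $\kappa$. It satisfies \eqref{logdefect} because $a'$ and $\psi'$ are $O(1/\ell)$.

The function $\rho(\ell)=Ve^{-\ell}$ decreases to $0$, with $\rho'=-\psi'e^{-\ell}$. On the punctured disc of radius $\rho(\kappa+1)$ define $u_1(x)=\psi(\ell)$, where $|x|=\rho(\ell)$. Then $\nabla u_1=-e^\ell\be$ and
\[
\int|\nabla u_1|^2=2\pi\int_{\kappa+1}^\infty V\psi'\,d\ell<\infty .
\]
Thus $u_1\in W^{1,2}$, and $u_1\to\infty$ at the origin. Along $u_1$ the argument of the sine vanishes. Hence
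\[
\partial_\xi F_1=\big(1-\tfrac12a\psi'\big)\nabla u_1=-\frac w\rho\,\be,\qquad
\dv\partial_\xi F_1=-\frac{w'}{\rho\rho'}=\tfrac12ae^{2\ell}=\partial_yF_1 .
\]
The flux through the circle $|x|=\rho$ is $-2\pi w$, which tends to $0$. So \eqref{EL} holds in the whole disc.

Now let $(\varrho,\omega)$ be polar coordinates in the target $\RR^2$. Choose $\chi_1\in C_c^\infty(\RR^2\setminus\{0\})$ with $0\le\chi_1\le1$ and $\chi_1=1$ near $S^1$. As $F_1$ is $2\pi$-periodic in $y$, the integrand
\[
F(y,\xi)=\chi_1(y)\Big(F_1\big(\omega(y),d\omega(y)\xi\big)+\tfrac12|d\varrho(y)\xi|^2\Big)+\tfrac12(1-\chi_1(y))|\xi|^2
\]
is well defined, and it has all the stated properties. Let $u=(\cos u_1,\sin u_1)$. In polar coordinates, a smooth variation of $u$ is to first order a variation of $(1,u_1)$ by compactly supported functions in $W^{1,2}\cap L^\infty$. Hence $u$ solves \eqref{EL}. It is bounded and has no limit at the origin.
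\end{proof}

\end{document}
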